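\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{fullpage,booktabs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Enc}{\mathsf{Enc}}
\newcommand{\Avg}{\mathrm{Avg}}
\newcommand{\tab}{\mathsf{tab}}

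\begin{document}

\title{Algorithms for Bounded Turnstile Streams Need Not Be\\ Linear Sketches, Not Even Adaptive Ones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Must a small-space algorithm that handles deletions be a linear sketch? Jiang, Liu, and Yu (2026), sharpening a theorem of Li, Nguyen, and Woodruff (STOC~2014), showed that it can be simulated by one if it tolerates all streams of polynomial length. Such streams pass through vectors with polynomially large entries. For \emph{binary} streams, which describe a changing set or simple graph, Kallaugher and Price (STOC~2020) gave a separation, but their problems become easy once the sketch gets a second, adaptive round. This left open whether adaptivity is all that linear sketches lack on sets and graphs.

We show that it is not. There is a total Boolean function that can be computed in one pass and $O(\log^2 n)$ bits on binary streams of polynomial length, while every adaptive linear sketch for it, with any number of rounds, has total size $2^{\Omega(\sqrt{\log n})}$. The same lower bound holds for the product of passes and space on strict turnstile streams of length $2n^2$. The algorithm also works when the intermediate entries are bounded by $B$, at the cost of a factor $\poly(B)$. For an explicit function we obtain the lower bound $2^{\Omega(\log^{1/3}n)}$.

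The separation comes from a general simulation theorem. We construct a linear code such that any bounded stream ending at a codeword gives a one-pass algorithm \emph{random access} to the message, for far more queries than it has bits of memory. The code is built from minors of Hankel matrices. These are affine along a family of lines that also forms a good sampler.
\end{abstract}

\newpage
{\small\tableofcontents}
\newpage

\section{Introduction}

In the turnstile model, a vector $x\in\Z^n$ starts at zero and receives a stream of updates, each of which adds $1$ or $-1$ to one coordinate. An algorithm must report a function of the final vector using far fewer than $n$ bits of memory. A basic instance is a set under insertions and deletions, such as the edge set of a simple graph. There an item is inserted only when it is absent and deleted only when it is present, so $x$ stays in $\{0,1\}^n$ at all times. Streams of this kind are called \emph{binary}.

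The standard way to cope with deletions is to keep a linear sketch $\calA x$. With several passes, the matrix of each pass may depend on the results of the earlier ones, and we speak of an \emph{adaptive} linear sketch. The classical algorithms for norms~\cite{AMS96}, frequent items~\cite{CCF04}, and dynamic graphs~\cite{AGM12} have one of these two forms. It is natural to ask whether every algorithm can be brought into such a form.

What is known depends on the vectors that the stream may visit. Li, Nguyen, and Woodruff~\cite{LNW14} proved that an algorithm which is correct on extremely long streams can be replaced by a linear sketch. Ai, Hu, Li, and Woodruff~\cite{AHLW16} proved a multi-pass version with adaptive sketches. Recently, Jiang, Liu, and Yu~\cite{JLY26} showed that polynomial length suffices for the one-pass statement. Their reduction buries the input under noise of polynomial magnitude, so it does not apply to binary streams.

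For binary streams, Kallaugher and Price~\cite{KP20} showed that the one-pass statement is false. Their problem asks for the labels on a triangle. It is hard for a sketch because the sketch has to be chosen before the triangle is located. Two rounds of sketching remove this difficulty: the first reads the edges at a sampled vertex, and the second reads the edge between its neighbors. Their separation is therefore consistent with the following form of the equivalence.

\begin{quote}
\emph{Can every one-pass, $S$-bit algorithm for binary streams be simulated by an adaptive linear sketch of total size $\poly(S,\log n)$?}
\end{quote}

A positive answer would give a normal form for algorithms on dynamic sets and simple graphs.

\subsection{Our results}

We answer this question in the negative, even when the sketch has an unlimited number of rounds.

\begin{theorem}[Informal separation, see Theorem~\ref{thm:main}]\label{thm:intro-main}
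There is a total function $f:\{0,1\}^n\to\{0,1\}$ that a randomized one-pass algorithm computes with $O(\log^2n)$ bits on all binary streams of length $\poly(n)$, while every randomized adaptive linear sketch for $f$ has total size $2^{\Omega(\sqrt{\log n})}$.
\end{theorem}

Thus simulating an $S$-bit algorithm can cost $2^{\Omega(S^{1/4})}$ bits of adaptive sketching. The algorithm does not rely on the entries being exactly $0$ or $1$. If the intermediate entries lie in $[-B,B]$, its space grows by a factor $O(B^5)$, so it stays polylogarithmic for polylogarithmic $B$.

The reason for the separation is that a bounded stream can be used as a random-access memory.

\begin{theorem}[Informal random access, see Theorem~\ref{thm:access} and Corollary~\ref{cor:access}]\label{thm:intro-access}
For every $N$ there is an explicit $\F_2$-linear code that maps messages $\mu\in\{0,1\}^N$ to codewords of length $n=2^{O(\log^2N)}$ and has the following property. Consider any algorithm that makes $N$ adaptive queries to $\mu$ and keeps $w$ bits between queries. It can be run with $O(w+\log^2n)$ bits in one pass over any binary stream of length $\poly(n)$ that ends at the encoding of $\mu$.
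\end{theorem}

The stream in this theorem may settle the coordinates in any order. It may toggle each of them many times, and it may pass through many other codewords on the way.

\subsection{Further separations}

\paragraph{Multi-pass algorithms and graph streams.}
Our lower bound holds for all algorithms that tolerate large intermediate entries, whether or not they are linear. In the language of graphs, it gives the following.

\begin{theorem}[see Corollary~\ref{cor:graphs}]
There is a Boolean function of labeled simple graphs on $v$ vertices that can be computed in one pass and $O(\log^2v)$ bits on polynomial-length streams in which the graph is always simple. If parallel edges may appear during the stream, then $p$ passes and $S$ bits suffice only when $pS\ge2^{\Omega(\sqrt{\log v})}$, although the final graph is still simple.
\end{theorem}

So a multi-pass lower bound for multigraph streams need not transfer to simple graph streams, even with a polynomial loss.

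\paragraph{An explicit function.}
The function in Theorem~\ref{thm:intro-main} contains a table whose existence is proved by counting. Moving the table into the input gives a function that is computable in polynomial time. It has the same upper bound and the lower bound $2^{\Omega(\log^{1/3}n)}$ (Theorem~\ref{thm:explicit}).

\paragraph{What remains open.}
Our gap is superpolynomial in the space of the algorithm, but it is only $n^{o(1)}$. We do not know whether it can be raised to $n^{\Omega(1)}$. Our functions are also designed for the purpose. In particular, we do not obtain a graph property that is invariant under relabeling the vertices.

\subsection{Related work}

\paragraph{Equivalences between streaming and sketching.}
The theorem of~\cite{JLY26} turns an $S$-bit algorithm for streams of length $\poly(D,n)$ into an $O(S)$-bit sketch for final vectors of norm at most $D$. Theorem~\ref{thm:main} shows that no such statement holds when the intermediate entries are polylogarithmic, even with adaptivity and polynomial overhead. Hosseini, Lovett, and Yaroslavtsev~\cite{HLY19} proved an equivalence for updates modulo~$2$, where an insertion looks the same as a deletion. Our algorithm uses the signs of the updates.

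\paragraph{Separations for restricted streams.}
The gap of~\cite{KP20} is $O(\log n)$ versus $\widetilde\Omega(n^{1/3})$, and their algorithm for binary streams allows any length. In these two respects it is stronger than ours, but it concerns one round of sketching and a promise problem. They also treat final entries $\pm M$ with intermediate entries below $2M$ in absolute value, and triangle counting on short streams. We borrow from them the idea of decoding optimistically and analyzing the stream after the decoded value last changes. Jayaram and Woodruff~\cite{JW18} and Chao, Cen, Ma, and Wang~\cite{CCMW26} beat linear sketches when the deletions are limited.

\paragraph{Codes that can be decoded in a stream.}
The closest techniques are those of Gupta and Zhang~\cite{GZ23} and Gupta, Guruswami, and Singhal~\cite{GGS24}. In their model a corrupted codeword arrives once, in a fixed order. They repeat a locally decodable code many times. The decoder of~\cite{GGS24} first learns the codeword at a few secret positions, uses these to recognize the copies with few errors, and reads one message bit from each such copy. Our decoder follows the same plan. In our model, however, the adversary chooses the order and can undo updates, so repetition does not help. We have to decode from an arbitrary portion of the stream that has only a tiny correlation with the codeword. We also use local decoding from a short list of advice strings, as in~\cite{STV01}, and the random self-reduction of polynomials~\cite{BF90}.

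\paragraph{Low-rank matrices and expansion.}
It is classical that minors are affine along rank-one directions; see, for example,~\cite{Ball77}. Minors of Hankel matrices are well studied in commutative algebra~\cite{BC01}. Low-rank matrices were used in~\cite{Gol23,DLW24} to build high-dimensional expanders, in which small subspaces fit together into an expanding structure. Our code needs a property of a similar kind.

\section{Technical overview}\label{sec:overview}

We begin by explaining how a bounded stream can reveal more than a small sketch of its final vector does.

\paragraph{Reading a bit from the progress of the stream.}
Let $y\in\{0,1\}^n$ be the final vector, and suppose that it is roughly balanced. Write $\chi=1-2y$, and write $u_t=1-2x^{(t)}$ for the current vector in the same form. The \emph{agreement} $G_t$ is the mean of the coordinatewise product $u_t\chi$. It moves from about $0$ to $1$ in steps of $2/n$. Hence the stream contains $R$ consecutive \emph{windows}, in each of which $G_t$ grows by $\Theta(1/R)$.

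Suppose that at the start of a window we know $\chi$ on a large set $\Pi$ of coordinates, up to one global sign. During the window we keep a single counter, the inner product on $\Pi$ between our guess for $\chi$ and the change of $u_t$. If $\Pi$ is a good sample of the coordinates, then the agreement also grows on $\Pi$, and the sign of the counter reveals the missing bit. This is where boundedness matters. A sample estimates the mean of $u_t\chi$ only when the entries of $u_t$ are small.

\paragraph{Warm-up: the Hadamard code.}
Let $y_a=\langle a,\mu\rangle$ for $a\in\F_2^N$, and suppose that we know $y$ on a random subspace $U$ of dimension $O(\log R)$. Then we know $y$ on the coset $e_i+U$ up to the single bit $\mu_i$, and this coset is a good sample. So each window answers one query of our choice. The example is useless as it stands, since $N=\log n$ and the whole message fits in memory.

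\paragraph{Two obstructions for shorter codes.}
We need sets $\Pi$ that are good samples and carry only one unknown. The obvious codes fail one of these requirements.
\begin{itemize}
\item In a repetition code, the copies of a message bit carry one unknown, but they are not a sample. The adversary can settle all of them before the algorithm asks for that bit.
\item In a Reed--Muller code of degree $d$, a random line is a sample. But a line through one known point still carries $d$ unknowns.
\end{itemize}

\subsection{Ruled functions}

We use functions $P:\F_q^m\to\F_q$ that are \emph{affine} on every line with direction $v(\lambda)=(1,\lambda,\dots,\lambda^{m-1})$. Given the value at one point of such a line, the only unknown is the slope. A hyperplane through the origin contains fewer than $m$ of the $q$ directions, so a random line of this kind is a good sample.

These functions form a space of dimension $2^{\Omega(m)}$. Indeed, the Hankel matrix of $v(\lambda)$ has rank one, so all Hankel minors qualify. Any $m$ of the directions form a basis, so $m$ windows take us from a known point to a random target. Interpolating through $m+1$ such targets gives $P$ at any point we like. With $q=2^{\Theta(m)}$, we can read $2^{\Omega(m)}$ message bits from a codeword of length $2^{O(m^2)}$.

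\subsection{Starting the decoder and keeping time}

The decoder needs known points to start from, and it needs to know when a window ends. Both come from the restriction $h$ of $P$ to one random curve of low degree. The points of the curve serve as starting points. The agreement along the curve tracks $G_t$ throughout the stream and serves as a clock.

To find $h$, we store a few coordinates on the curve and list-decode them after every update. We run a separate decoder for each polynomial on the list, starting afresh whenever it enters the list. When the true $h$ enters for the last time, $G_t$ is at most $3/4$. Enough progress remains for all $R$ windows.

\subsection{A function that is hard for linear sketches}

Cut the message into blocks of $O(\log n)$ bits, look up each block in its own table, and take the parity of the results. This is easy with random access. For suitable tables, a moment computation shows that the parity has correlation $2^{-\Omega(N)}$ with every character of $\Z^n$ evaluated at the codeword. On the other hand, an algorithm that tolerates large noise correlates with some character, by Fourier inversion.

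\subsection{Organization}

Section~\ref{sec:prelim} defines the models. Section~\ref{sec:code} constructs the code, and Section~\ref{sec:access} proves the random-access theorem. Section~\ref{sec:lower} proves the lower bound and is independent of Sections~\ref{sec:code} and~\ref{sec:access}. Section~\ref{sec:applications} combines the two sides.

\section{Preliminaries and notations}\label{sec:prelim}

Logarithms are to base two. An expectation over a finite set refers to the uniform distribution.

\subsection{Streams, algorithms, and adaptive sketches}

We follow the conventions of~\cite{JLY26}. Randomness is public and independent of the stream, and we charge only for the state that is kept between updates.

\begin{definition}[Streams]
A \emph{stream} of length $L$ is a sequence of $L$ updates $\pm e_i$. We write $x^{(t)}\in\Z^n$ for the sum of the first $t$ updates, and we call $x^{(L)}$ the \emph{final vector}. The stream is \emph{strict} if every $x^{(t)}$ is nonnegative, and \emph{binary} if every $x^{(t)}$ lies in $\{0,1\}^n$. For an integer $B\ge1$, it is \emph{$B$-bounded} if $\|x^{(t)}\|_\infty\le B$ for every $t$.
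\end{definition}

\begin{definition}[Streaming algorithms]
An \emph{$S$-bit, $p$-pass algorithm} is a distribution over deterministic algorithms that read the stream $p$ times and have at most $2^S$ states, where $S\ge1$. It \emph{computes} $f:\{0,1\}^n\to\{0,1\}$ on a class of streams if it outputs $f(y)$ with probability at least $2/3$ on every stream in the class whose final vector $y$ lies in $\{0,1\}^n$.
\end{definition}

\begin{definition}[Adaptive linear sketches]
A deterministic \emph{adaptive linear sketch} proceeds in rounds. In round $i$, depending on what it has seen so far, it chooses a homomorphism $\calA_i$ from $\Z^n$ to a finite Abelian group $\Gamma_i$ and learns $\calA_i(y)$. Its \emph{total size} is the maximum of $\sum_i\lceil\log|\Gamma_i|\rceil$ over all runs. A randomized sketch of total size $S$ is a distribution over deterministic ones of total size at most $S$. It computes $f$ if it is correct with probability at least $2/3$ on every $y\in\{0,1\}^n$.
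\end{definition}

An integer measurement with $\poly(n)$-bounded coefficients can be taken modulo a large number, so it costs $O(\log n)$ bits in this model.

\begin{definition}[Query programs]
A \emph{$Q$-query program with $w$ bits of memory} is a deterministic procedure $\calQ$ with $2^w$ states and oracle access to a function $P$. In step $j\in[Q]$ it queries a point determined by $j$ and its state. Its next state is determined by $j$, its state, and the answer. The last state determines the output $\calQ^P$.
\end{definition}

\subsection{Finite fields and random curves}

Let $q=2^s$, $\F=\F_q$, and $\F^*=\F\setminus\{0\}$. Let $\Tr:\F\to\F_2$ be the trace and put $\psi(c)\coloneqq(-1)^{\Tr(c)}$. Then
\begin{equation}\label{eq:char}
\E_{a\in\F^*}\,\psi(ac)=
\begin{cases}1,&c=0,\\-1/(q-1),&c\ne0.\end{cases}
\end{equation}
The functions $z\mapsto\psi(\langle\xi,z\rangle)$ for $\xi\in\F^m$ form an orthonormal basis of the real functions on $\F^m$. We write $\widehat\varphi(\xi)$ for the coefficients of $\varphi$ in this basis. We fix a basis $\varepsilon_1,\dots,\varepsilon_s$ of $\F$ over $\F_2$. For $\beta\ne0$, the signs $\psi(\beta\varepsilon_1c),\dots,\psi(\beta\varepsilon_sc)$ determine $c$.

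A \emph{random curve of order $r$} is a map $\gamma:\F\to\F^m$ whose coordinates are independent uniformly random polynomials of degree less than $r$. We use the following standard tail bound (compare~\cite{BR94}); see Appendix~\ref{app:curve} for a proof.

\begin{fact}[Random curves are samplers]\label{fact:curve}
Let $r\le q$ be a positive even integer, and let $\gamma$ be a random curve of order $r$. For every $\varphi:\F^m\to[-1,1]$,
\[
\Pr_\gamma\Bigl[\bigl|\E_{\tau\in\F}\,\varphi(\gamma(\tau))-\E\varphi\bigr|>2r/\sqrt q\Bigr]\le2^{-r}.
\]
\end{fact}

\subsection{Global parameters}

Table~\ref{tab:params} collects the symbols that recur below.

\begin{table}[h]
\centering\small
\begin{tabular}{ll}
\toprule
Symbol & Role\\
\midrule
$W$ & Bound on the length of the stream.\\
$B,\ b$ & Bound on the intermediate entries, and $b=2B+1$.\\
$q=2^s,\ m$ & Field size and number of variables. Always $2\le m\le q$.\\
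$Q,\ w$ & Number of queries and memory of the simulated program.\\
$R,\ \delta$ & Number of windows and sampling accuracy.\\
$r,\ K$ & Order of the random curve and number of stored coordinates.\\
$N=J\ell$ & Message length, cut into $J$ blocks of $\ell$ bits.\\
\bottomrule
\end{tabular}
\caption{Global parameters.}\label{tab:params}
\end{table}

\section{A code whose lines are samplers}\label{sec:code}

In this section we define the code and prove the three properties that the decoder uses. Section~\ref{subsec:ruled} shows that the code has large dimension. Section~\ref{subsec:probes} shows that certain sets of coordinates are good samples, and that each of them carries one unknown bit.

\subsection{Ruled functions}\label{subsec:ruled}

For $\lambda\in\F$, put $v(\lambda)\coloneqq(1,\lambda,\dots,\lambda^{m-1})\in\F^m$. By Vandermonde, any $m$ of these vectors with distinct $\lambda$ form a basis.

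\begin{definition}[Ruled functions and their encodings]
A function $P:\F^m\to\F$ is \emph{ruled} if for all $z\in\F^m$ and $\lambda\in\F$ there is a \emph{slope} $c_P(z,\lambda)\in\F$ with
\[
P(z+\tau v(\lambda))=P(z)+\tau\,c_P(z,\lambda)\qquad(\tau\in\F).
\]
We write $\calP_m$ for the vector space of ruled functions. Let $\Omega\coloneqq\F^m\times\F^*$. The \emph{encoding} $\Enc(P)\in\{0,1\}^\Omega$ and its sign vector $\chi_P=1-2\Enc(P)$ are
\[
\Enc(P)(z,a)\coloneqq\Tr(aP(z)),\qquad\chi_P(z,a)=\psi(aP(z)).
\]
\end{definition}

The map $\Enc$ is linear over $\F_2$.

\begin{lemma}[Degree and balance]\label{lem:degree}
Every $P\in\calP_m$ is given by a polynomial of total degree at most $m$. If $P\ne0$, then $\E\chi_P\le m/q$.
\end{lemma}

\begin{proof}
Take coordinates with respect to a basis $v(\lambda_1),\dots,v(\lambda_m)$. Then $P$ is affine in each coordinate separately, so it is given by a multilinear polynomial in these $m$ coordinates. If $P\ne0$, then \eqref{eq:char} and the Schwartz--Zippel lemma give $\E\chi_P\le\Pr_z[P(z)=0]\le m/q$.
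\end{proof}

\begin{lemma}[Many ruled functions]\label{lem:many}
Let $m=3k-1$ and $N\le\binom{2k}k$. There are explicit points $z_1,\dots,z_N\in\F^m$ and functions $P_1,\dots,P_N\in\calP_m$ such that $P_i(0)=0$, $P_i(z_i)=1$, and $P_i(z_j)=0$ for $j\ne i$.
\end{lemma}

\begin{proof}
View $z=(z^0,\dots,z^{3k-2})$ as the linear functional on polynomials of degree at most $3k-2$ with $z[X^i]=z^i$. Then $v(\lambda)$ is evaluation at $\lambda$. Fix $\Lambda\subseteq\F$ with $|\Lambda|=2k$. For $\nu\in\Lambda$, let $D_\nu$ be the polynomial of degree $2k-1$ that is $1$ at $\nu$ and $0$ on the rest of $\Lambda$. For a $k$-element set $I\subseteq\Lambda$, define a $k\times k$ matrix and a point by
\[
H_I(z)\coloneqq\bigl(z[X^iD_\nu]\bigr)_{0\le i<k,\ \nu\in I},
\qquad
z_I\coloneqq\sum_{\lambda\in I}v(\lambda).
\]
The matrix $H_I(z)$ is linear in $z$, and $H_I(v(\lambda))=(\lambda^iD_\nu(\lambda))_{i,\nu}$ has rank at most one. Expand $\det(H_I(z)+\tau H_I(v(\lambda)))$ by multilinearity in the columns. Every term that takes two columns from $H_I(v(\lambda))$ vanishes. Hence the determinant is affine in $\tau$, and $\det H_I$ is ruled.

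The $(i,\nu)$ entry of $H_I(z_{I'})$ is $\nu^i$ if $\nu\in I'$ and $0$ otherwise. So this matrix has a zero column when $I'\ne I$, and it is an invertible Vandermonde matrix when $I'=I$. Put $P_I(z)\coloneqq\det H_I(z)/\det H_I(z_I)$, and keep $N$ of the sets $I$.
\end{proof}

For a message $\mu\in\{0,1\}^N$ we write
\begin{equation}\label{eq:message}
P_\mu\coloneqq\sum_{i=1}^N\mu_iP_i,\qquad\text{so that}\qquad P_\mu(z_i)=\mu_i\quad\text{and}\quad P_\mu(0)=0.
\end{equation}

\subsection{Probes}\label{subsec:probes}

\begin{definition}[Probes]
A \emph{probe} is a triple $\pi=(z,\lambda,\beta)\in\F^m\times\F\times\F^*$. Its coordinates are
\[
\pi(a)\coloneqq\bigl(z+\beta a^{-1}v(\lambda),\,a\bigr)\in\Omega\qquad(a\in\F^*).
\]
For $\varphi:\Omega\to\mathbb R$, put $\Avg_\pi(\varphi)\coloneqq\E_{a\in\F^*}\,\varphi(\pi(a))$.
\end{definition}

For a ruled function $P$ we have $aP(z+\beta a^{-1}v(\lambda))=aP(z)+\beta c_P(z,\lambda)$. Therefore
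\begin{equation}\label{eq:onebit}
\chi_P(\pi(a))=\psi(aP(z))\cdot\psi(\beta c_P(z,\lambda)).
\end{equation}
In other words, the value $P(z)$ determines the codeword on the probe up to one global sign. The next lemma says that a random probe is a good sample.

\begin{lemma}[Probes are samplers]\label{lem:sampler}
Let $\varphi:\Omega\to[-b,b]$ and $\delta>0$. For a uniformly random probe $\pi$,
\[
\Pr\bigl[|\Avg_\pi(\varphi)-\E\varphi|>\delta\bigr]\le\frac{2mb^2}{q\delta^2}.
\]
\end{lemma}

\begin{proof}
Put $\varphi_a(z)\coloneqq\varphi(z,a)-\E_{z'}\varphi(z',a)$, so that $\E\varphi_a=0$ and $\E\varphi_a^2\le b^2$. A probe has exactly one coordinate for each $a$. Hence
\[
\Avg_\pi(\varphi)-\E\varphi=\E_a\,\varphi_a(z+\beta a^{-1}v(\lambda)).
\]
The mean square of this quantity is $\E_{a,a'}\Gamma(a,a')$, where
\[
\Gamma(a,a')\coloneqq\E_{z,\lambda,\beta}\;\varphi_a(z+\beta a^{-1}v(\lambda))\,\varphi_{a'}(z+\beta a'^{-1}v(\lambda)).
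\]
We have $\Gamma(a,a)\le b^2$. If $a\ne a'$, then $\theta\coloneqq\beta(a'^{-1}-a^{-1})$ is uniform in $\F^*$, and
\[
\Gamma(a,a')=\sum_{\xi\ne0}\widehat{\varphi_a}(\xi)\,\widehat{\varphi_{a'}}(\xi)\;\E_{\lambda,\theta}\,\psi\bigl(\theta\langle\xi,v(\lambda)\rangle\bigr).
\]
For $\xi\ne0$, the polynomial $\lambda\mapsto\langle\xi,v(\lambda)\rangle$ has at most $m-1$ roots. By \eqref{eq:char}, the last expectation lies between $-1/(q-1)$ and $(m-1)/q$, so its absolute value is at most $m/q$. Cauchy--Schwarz and Parseval give $|\Gamma(a,a')|\le mb^2/q$. The mean square is thus at most $b^2/(q-1)+mb^2/q\le2mb^2/q$, and Chebyshev's inequality finishes the proof.
\end{proof}

\section{From bounded streams to random access}\label{sec:access}

This section proves the simulation theorem. Let $Q,B\ge1$ and $W\ge2$. Let $r$ be the least even integer with $2^r\ge200(W+1)$, and put
\[
b\coloneqq2B+1,\qquad R\coloneqq Qm(m+1),\qquad\delta\coloneqq\frac1{32R},\qquad K\coloneqq1024\,b^4mrs.
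\]
The streams in this section have coordinates indexed by $\Omega$, so $n=q^m(q-1)$.

\begin{theorem}[Random access]\label{thm:access}
Assume that
\begin{equation}\label{eq:q}
q/s\ge10^6\,(mbr)^2R^3.
\end{equation}
Let $\calQ$ be a $Q$-query program with $w$ bits of memory, whose oracle is a function from $\F^m$ to $\F$. There is a one-pass algorithm for $B$-bounded streams that uses
\[
O\bigl(B^2w+B^5s(s+m\log W)\bigr)
\]
bits and has the following guarantee. If the stream has length at most $W$ and its final vector is $\Enc(P)$ for some $P\in\calP_m$, then the algorithm outputs $\calQ^P$ with probability at least $24/25$.
\end{theorem}

\paragraph{Roadmap.}
Section~\ref{subsec:alg} describes the algorithm and bounds its space. Section~\ref{subsec:good} states four properties of the curve and the stored coordinates. Section~\ref{subsec:correct} uses them to show that the right decoder sees $R$ windows and reads the correct slope in each.

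\subsection{The algorithm}\label{subsec:alg}

Write $u_t\coloneqq1-2x^{(t)}$, so that $u_t:\Omega\to[-b,b]$.

\begin{definition}[Routes]
A \emph{random route} from $z$ to $z'$ is generated as follows. Choose a uniformly random sequence of distinct elements $\lambda_1,\dots,\lambda_m\in\F$ and a uniformly random $\beta\in\F^*$. Write $z'-z=\sum_{j=1}^m\theta_jv(\lambda_j)$, and put $z^{(j)}\coloneqq z+\sum_{i\le j}\theta_iv(\lambda_i)$. Thus $z^{(0)}=z$ and $z^{(m)}=z'$. The \emph{probes of step $j$} are the $s$ triples $(z^{(j-1)},\lambda_j,\beta\varepsilon_i)$ with $i\in[s]$.
\end{definition}

\paragraph{Candidates.}
The public randomness contains a random curve $\gamma$ of order $r$. It also contains a \emph{sample} of $K$ independent uniform pairs $(\tau_i,a_i)\in\F\times\F^*$. The algorithm stores the current values of the $K$ coordinates $(\gamma(\tau_i),a_i)$.

A \emph{candidate} is a polynomial $h\in\F[X]$ of degree less than $mr$. Its \emph{score} and its \emph{clock} at time $t$ are
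\[
\sigma_h(t)\coloneqq\frac1K\sum_{i=1}^Ku_t(\gamma(\tau_i),a_i)\,\psi(a_ih(\tau_i)),
\qquad
C_h(t)\coloneqq\E_{\tau\in\F,\,a\in\F^*}\;u_t(\gamma(\tau),a)\,\psi(ah(\tau)).
\]
The scores can be computed from the stored coordinates. A candidate is \emph{active} at time $t$ if $\sigma_h(t)\ge1/2$. If more than $8b^2$ candidates are ever active at once, the algorithm aborts. Whenever $h$ becomes active, the algorithm starts a new \emph{thread} for $h$. It discards the thread as soon as $h$ is no longer active.

\paragraph{Windows.}
A thread for $h$ divides the rest of the stream into windows. Its first window opens when it starts. A window that opens at time $t$ closes at the first time $t'>t$ with
\[
C_h(t')-C_h(t)\ge5\delta,
\]
and the next window opens at $t'$. The thread does not know $C_h(t)$. However, the change of $C_h$ since time $t$ is a known linear function of the updates since time $t$, so one counter suffices.

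\paragraph{Threads.}
A thread runs $\calQ$ on the assumption that $h=P\circ\gamma$. Fix distinct $\alpha_0,\dots,\alpha_m\in\F^*$. The thread answers a query $z^\star$ as follows.
\begin{enumerate}
\item It picks a uniform $\omega\in\F^m$. The \emph{targets} are the $m+1$ points $z^\star+\alpha_i\omega$.
\item For each target in turn, it picks a uniform $\tau\in\F$ and a random route from $\gamma(\tau)$ to the target. It sets $\rho\coloneqq h(\tau)$, which is its claimed value of $P$ at the current point of the route.
\item It spends one window $[t,t']$ on each step $j$ of the route. For each of the $s$ probes $\pi$ of this step, it maintains the counter
\begin{equation}\label{eq:counter}
\sum_{a\in\F^*}\psi(a\rho)\,\bigl(u_{t'}-u_t\bigr)(\pi(a)).
\end{equation}
When the window closes, it takes the unique $c\in\F$ such that $\psi(\beta\varepsilon_ic)$ is the sign of the $i$-th counter for every $i$, treating zero as positive. It then replaces $\rho$ by $\rho+\theta_jc$.
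\item The last value of $\rho$ on each route is the claimed value at its target. The thread interpolates a polynomial of degree at most $m$ through these values at $\alpha_0,\dots,\alpha_m$, and answers with its value at $0$.
\end{enumerate}
The random choices for the $j$-th query come from the $j$-th of $Q$ independent portions of the public randomness. These portions are shared by all threads and are independent of $\gamma$ and the sample. After $R$ windows the thread has finished $\calQ$, and it keeps the last state of $\calQ$.

\paragraph{Output.}
If all stored coordinates are zero at the end of the stream, the algorithm outputs the result of $\calQ$ on the zero function. Otherwise, if exactly one candidate is active and its thread has finished, it outputs the result of that thread. In the remaining cases the output is arbitrary.

\paragraph{Space.}
The stored coordinates take $O(K\log b)=O(B^5ms\log W)$ bits. A thread keeps $h$, the state of $\calQ$, the index of its window, $O(m)$ field elements, and $s+1$ counters. Its targets and routes can be recomputed from these and the public randomness. After the clock is scaled by $q(q-1)$, every counter is an integer of absolute value at most $2bq^2$. By \eqref{eq:q} we have $b,R\le q$, so a thread takes $O(w+mrs+s^2)$ bits. There are at most $8b^2$ threads. This proves the space bound on every $B$-bounded stream, whatever its final vector.

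\subsection{Good curves and samples}\label{subsec:good}

Fix a $B$-bounded stream of length $L\le W$ with final vector $\Enc(P)$. By Lemma~\ref{lem:degree}, the polynomial $h^*\coloneqq P\circ\gamma$ is a candidate. Put
\[
g_t\coloneqq u_t\chi_P:\Omega\to[-b,b],\qquad G_t\coloneqq\E g_t.
\]
Then $G_L=1$, and $|G_t-G_{t-1}|=2/n\le\delta$ for every $t$.

Call a probe $\pi$ \emph{accurate at time $t$} if $|\Avg_\pi(g_t)-G_t|\le\delta$. For $z\in\F^m$, let $\mathrm{bad}_t(z)$ be the probability that a random route from $z$ to a uniformly random point contains a probe that is not accurate at time $t$. The functions $g_t$ and $\mathrm{bad}_t$ depend only on the stream.

\begin{lemma}\label{lem:good}
With probability at least $97/100$ over $\gamma$ and the sample, the following hold for all $0\le t\le L$ and all candidates $h\ne0$.
\begin{enumerate}[label=\textup{(G\arabic*)},leftmargin=*]
\item $|C_{h^*}(t)-G_t|\le\delta$.
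\item $\E_{\tau\in\F}\,\mathrm{bad}_t(\gamma(\tau))\le1/(200R)$.
\item $|\sigma_{h^*}(t)-C_{h^*}(t)|\le1/10$.
\item $\frac1K\sum_{i=1}^K\psi(a_ih(\tau_i))\le1/(8b^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first bound the mean of $\mathrm{bad}_t$. Let the endpoints $z,z'$ of a random route be independent and uniform. Then $z$ is independent of $(z'-z,\lambda_1,\dots,\lambda_m,\beta)$, and this tuple determines $z^{(j-1)}-z$. So $z^{(j-1)}$ is uniform and independent of $(\lambda_j,\beta)$. Hence each of the $ms$ probes of the route is a uniformly random probe. Lemma~\ref{lem:sampler} and \eqref{eq:q} give
\begin{equation}\label{eq:meanbad}
\E_z\,\mathrm{bad}_t(z)\le ms\cdot\frac{2mb^2}{q\delta^2}=\frac{2048\,m^2sb^2R^2}q\le\frac1{400R}.
\end{equation}

By \eqref{eq:q}, we also have $r\le q$ and $2r/\sqrt q\le1/(500\,bR)$. Apply Fact~\ref{fact:curve} to the functions $\mathrm{bad}_t$ and $z\mapsto b^{-1}\E_a\,g_t(z,a)$ for all $t$. The total failure probability is at most $2(W+1)2^{-r}\le1/100$. For the first kind of function, the conclusion and \eqref{eq:meanbad} give (G2). For the second kind, it gives (G1), because $C_{h^*}(t)=\E_\tau\E_a\,g_t(\gamma(\tau),a)$.

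Now fix $\gamma$. The score $\sigma_{h^*}(t)$ is an average of $K$ independent variables in $[-b,b]$ with mean $C_{h^*}(t)$. By Hoeffding's inequality, (G3) fails with probability at most
\[
2(W+1)e^{-K/(200b^2)}\le2(W+1)e^{-r}\le1/100.
\]
For a candidate $h\ne0$, each term in (G4) has mean at most $mr/q\le1/(16b^2)$, by \eqref{eq:char}. There are $q^{mr}$ candidates. By Hoeffding's inequality, (G4) fails with probability at most
\[
q^{mr}e^{-K/(512b^4)}=2^{mrs}e^{-2mrs}\le1/100.\qedhere
\]
\end{proof}

\subsection{Correctness}\label{subsec:correct}

\begin{lemma}[The list is short]\label{lem:list}
Under \textup{(G4)}, the algorithm does not abort, and $h^*$ is the only active candidate at time $L$.
\end{lemma}

\begin{proof}
To each candidate $h$ assign the vector $\phi_h\coloneqq(\psi(a_ih(\tau_i)))_{i\le K}$, and use the normalized inner product on $\mathbb R^K$. For $h\ne h'$, property (G4) applied to $h-h'$ gives $\langle\phi_h,\phi_{h'}\rangle\le1/(8b^2)$. Let $\bar u$ be the restriction of $u_t$ to the stored coordinates, and suppose that $M\ge1$ candidates are active at time $t$. Summing over them,
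\[
\frac M2\le\Bigl\langle\bar u,\sum_h\phi_h\Bigr\rangle\le b\sqrt{M+\frac{M^2}{8b^2}}.
\]
Squaring gives $M\le8b^2$. At time $L$ we have $\bar u=\phi_{h^*}$. So $h^*$ has score $1$, and every other candidate has score at most $1/(8b^2)$.
\end{proof}

\begin{lemma}[There are enough windows]\label{lem:windows}
Assume $P\ne0$ and \textup{(G1)--(G4)}. Then some stored coordinate is nonzero at time $L$. The last thread of $h^*$ completes $R$ windows, and their endpoints $t_0<t_1<\dots<t_R$ satisfy $G_{t_{j+1}}-G_{t_j}\ge3\delta$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:degree} gives $G_0\le m/q$. By (G1) and (G3),
\[
\sigma_{h^*}(0)\le m/q+\delta+1/10<1/2.
\]
Since $\sigma_{h^*}(L)=1$, the stored coordinates at time $L$ differ from those at time $0$. This proves the first claim.

Let $t_0\ge1$ be the last time at which $h^*$ becomes active. The thread started at $t_0$ is never discarded. Since $\sigma_{h^*}(t_0-1)<1/2$, properties (G1) and (G3) give
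\[
G_{t_0}\le G_{t_0-1}+\delta\le1/2+1/10+2\delta\le3/4.
\]
We show by induction that $t_j$ exists and that $G_{t_j}\le3/4+8\delta j$. Suppose this holds for some $j<R$. Then $G_{t_j}\le1-8\delta$, so (G1) gives $C_{h^*}(L)-C_{h^*}(t_j)\ge6\delta$. Hence the window that opens at $t_j$ closes at some time $t_{j+1}\le L$. The clock has gained at least $5\delta$ at time $t_{j+1}$, and less than $5\delta$ at time $t_{j+1}-1$. Using (G1) at these times,
\[
3\delta\le G_{t_{j+1}}-G_{t_j}\le\bigl(G_{t_{j+1}-1}-G_{t_j}\bigr)+\delta\le8\delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:access}]
Fix a curve and a sample that satisfy (G1)--(G4). If $P=0$, the algorithm does not abort and all stored coordinates end at zero, so the output is correct. Let $P\ne0$. By Lemmas~\ref{lem:list} and~\ref{lem:windows}, the output is that of the last thread of $h^*$. The times $t_0,\dots,t_R$ are determined by the stream, the curve, and the sample. They do not depend on the random choices of the thread.

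Let $z_1^\star,\dots,z_Q^\star$ be the queries that $\calQ$ makes when all its answers are correct. These points depend only on $P$. Consider the $Q(m+1)=R/m$ routes that the random choices of the thread would generate for these queries. Each of them is a random route from $\gamma(\tau)$, with $\tau$ uniform, to an independent uniform target. Each is assigned to $m$ consecutive windows, which have $m+1$ fixed endpoints. By (G2), the probability that some route contains a probe that is not accurate at one of these endpoints is at most
\[
\frac Rm\cdot(m+1)\cdot\frac1{200R}\le\frac1{100}.
\]
Assume that this does not happen.

We claim that the thread follows these routes and that all its claimed values are correct. We argue by induction over the windows. At the start of a route, $\rho=h^*(\tau)=P(\gamma(\tau))$. Consider step $j$ of a route, with window $[t,t']$, and suppose that $\rho=P(z^{(j-1)})$. Put $c\coloneqq c_P(z^{(j-1)},\lambda_j)$, and let $\pi$ be the $i$-th probe of the step. By \eqref{eq:onebit}, we have $\psi(a\rho)=\psi(\beta\varepsilon_ic)\,\chi_P(\pi(a))$. Hence the counter \eqref{eq:counter} equals
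\[
(q-1)\,\psi(\beta\varepsilon_ic)\,\bigl(\Avg_\pi(g_{t'})-\Avg_\pi(g_t)\bigr).
\]
The last factor is at least $G_{t'}-G_t-2\delta\ge\delta>0$. So the thread recovers the slope $c$, and its new value is $\rho+\theta_jc=P(z^{(j)})$.

It follows that the values at all $m+1$ targets of a query $z^\star$ are correct. The polynomial $\alpha\mapsto P(z^\star+\alpha\omega)$ has degree at most $m$, so the interpolation returns $P(z^\star)$, and the next query is the intended one. This completes the induction, and the output is $\calQ^P$. The total failure probability is at most $3/100+1/100$.
\end{proof}

We record the choice of parameters that we use later.

\begin{corollary}\label{cor:access}
Let $k$ be sufficiently large and $s=11k$. Suppose that
\[
k\le m\le300k^2,\qquad Q\le2\cdot4^k,\qquad B\le2^k,\qquad1\le\log W\le2^k.
\]
Then Theorem~\ref{thm:access} applies, and the algorithm uses $O(B^2w+B^5\log n\log W)$ bits.
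\end{corollary}

\begin{proof}
We have $b,r=O(2^k)$ and $R\le4^k\poly(k)$. So the right-hand side of \eqref{eq:q} is at most $2^{10k}\poly(k)$, which is less than $2^{11k}/(11k)$. For the space bound, note that $s=O(m)$ and $ms\le\log n$.
\end{proof}

Theorem~\ref{thm:intro-access} is the case $m=3k-1$ and $B=1$, with the code $\mu\mapsto\Enc(P_\mu)$ from \eqref{eq:message}.

\section{Lower bound for streams with large entries}\label{sec:lower}

We now find, for an arbitrary encoding, a function of the message that is easy with random access and hard for linear sketches. We first show that the function is uncorrelated with all characters, and then turn this into a communication bound. We write $\T=\mathbb R/\Z$ and $e(\theta)=e^{2\pi i\theta}$.

\subsection{Tabulation is uncorrelated with characters}

Let $N=J\ell$, and cut $\mu\in\{0,1\}^N$ into blocks $\mu^1,\dots,\mu^J\in\{0,1\}^\ell$. For a table $T:[J]\times\{0,1\}^\ell\to\{0,1\}$, define
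\[
\tab_T(\mu)\coloneqq T(1,\mu^1)\oplus\dots\oplus T(J,\mu^J).
\]
This is simple tabulation hashing~\cite{PT12} with one output bit.

\begin{lemma}\label{lem:tab}
Let $E:\{0,1\}^N\to\{0,1\}^{n_0}$ be any map, and suppose that $\ell$ is even and $2^{\ell/2}\ge16n_0$. There is a table $T$ such that
\[
\Bigl|\E_\mu\,(-1)^{\tab_T(\mu)}e(\langle\zeta,E(\mu)\rangle)\Bigr|\le2^{1-N/8}\qquad\text{for all }\zeta\in\T^{n_0}.
\]
\end{lemma}

\begin{proof}
Choose $T$ uniformly at random, and write $Z_\zeta$ for the expectation in the statement. Let $d\coloneqq2^{\ell/2}$, an even integer. Expand $|Z_\zeta|^d$ as an expectation over $d$ independent messages $\mu_1,\dots,\mu_d$. Averaging over $T$ kills a term unless, for every $j$, each string occurs an even number of times among $\mu_1^j,\dots,\mu_d^j$.

For one $j$, this event requires a perfect matching of the $d$ indices into pairs with equal blocks. There are at most $d^{d/2}$ matchings, so the event has probability at most $d^{d/2}2^{-\ell d/2}=2^{-\ell d/4}$. The $J$ blocks are independent, so $\E_T|Z_\zeta|^d\le2^{-Nd/4}$. By Markov's inequality,
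\[
\Pr_T\bigl[|Z_\zeta|>2^{-N/8}\bigr]\le2^{-Nd/8}\le2^{-2Nn_0}.
\]
The grid $(2^{-N}\Z/\Z)^{n_0}$ has $2^{Nn_0}$ points, so some table has $|Z_\zeta|\le2^{-N/8}$ on the whole grid. Rounding an arbitrary $\zeta$ to the grid changes $Z_\zeta$ by at most $2\pi n_02^{-N}$. This is at most $2^{-N/8}$, because $16n_0\le2^{N/2}$.
\end{proof}

\subsection{From correlation to space}

As in~\cite{LNW14,JLY26}, the hard streams add large noise to the input and then remove it. One block of noise is enough here. The argument is the usual Fourier bound on the discrepancy of a rectangle.

\begin{proposition}\label{prop:lower}
Let $E$ and $T$ be as in Lemma~\ref{lem:tab}. Let $Y:\{0,1\}^N\to\{0,1\}^n$ be a map each of whose coordinate functions is $E_i$ or $1-E_i$ for some $i$. Let $f:\{0,1\}^n\to\{0,1\}$ satisfy $f(Y(\mu))=\tab_T(\mu)$ for all $\mu$. Then the following hold.
\begin{enumerate}
\item Every randomized adaptive linear sketch for $f$ has total size at least $N/16-2$.
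\item If an $S$-bit, $p$-pass algorithm computes $f$ on strict $n$-bounded streams of length at most $2n^2$, then $pS\ge N/16-2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mu\in\{0,1\}^N$ and $x\in\{0,\dots,n-1\}^n$ be independent and uniform. Alice receives $x+Y(\mu)$ and Bob receives $x$. We claim that a deterministic protocol whose transcript determines $\tab_T(\mu)$ with probability at least $2/3$ uses $c\ge N/8-4$ bits.

The protocol partitions $\{0,\dots,n\}^n\times\{0,\dots,n-1\}^n$ into at most $2^c$ rectangles $U\times V$, on each of which its output is constant. Put $\widehat U(\zeta)\coloneqq\sum_{x\in U}e(-\langle\zeta,x\rangle)$, and define $\widehat V$ in the same way. For every $y\in\Z^n$,
\[
\Pr_x[x+y\in U,\ x\in V]=n^{-n}\int_{\T^n}\widehat U(\zeta)\,\overline{\widehat V(\zeta)}\,e(\langle\zeta,y\rangle)\,d\zeta.
\]
By Cauchy--Schwarz and Parseval,
\[
n^{-n}\int_{\T^n}|\widehat U|\,|\widehat V|\le n^{-n}\sqrt{|U|\,|V|}\le(1+1/n)^{n/2}<2.
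\]
For each $\zeta\in\T^n$, the hypothesis on $Y$ gives $\zeta'\in\T^{n_0}$ and $\theta\in\T$ with $\langle\zeta,Y(\mu)\rangle=\theta+\langle\zeta',E(\mu)\rangle$ for all $\mu$. Lemma~\ref{lem:tab} therefore yields
\[
\Bigl|\E_{\mu,x}\,(-1)^{\tab_T(\mu)}\,\mathbf 1[x+Y(\mu)\in U,\ x\in V]\Bigr|\le2^{2-N/8}.
\]
The sign of the output has correlation at least $1/3$ with $(-1)^{\tab_T(\mu)}$. Summing over the rectangles gives $1/3\le2^{c+2-N/8}$, which proves the claim. By fixing the best seed, the claim extends to public-coin protocols.

The players can simulate an adaptive sketch of total size $S$ with $2S$ bits. In round $i$ they exchange $\calA_i(x+Y(\mu))$ and $\calA_i(x)$, and subtract. This proves the first item.

For the second item, Alice inserts $x+Y(\mu)$ and then Bob deletes $x$. This stream is strict and $n$-bounded, it has length at most $2n^2$, and it ends at $Y(\mu)$. Passing the state back and forth and announcing the output costs $(2p-1)S+1\le2pS$ bits.
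\end{proof}

\section{Applications to streaming separations}\label{sec:applications}

Throughout this section, $k$ is sufficiently large and
\[
s\coloneqq11k,\qquad n_0\coloneqq q^{3k-1}(q-1),\qquad\ell\coloneqq66k^2+8,\qquad J\coloneqq\Bigl\lfloor\tbinom{2k}k\big/\ell\Bigr\rfloor,\qquad N\coloneqq J\ell.
\]
Then $2^k\le N\le4^k$ and $2^{33k^2-1}\le n_0<2^{33k^2}$, so $2^{\ell/2}\ge16n_0$. Let $P_\mu\in\calP_{3k-1}$ be as in \eqref{eq:message}, and put $E(\mu)\coloneqq\Enc(P_\mu)\in\{0,1\}^{n_0}$. The map $E$ is linear over $\F_2$. It is injective, because $E(\mu)(z_i,a)=\mu_i$ for every $a$ with $\Tr(a)=1$. Fix a table $T_0$ given by Lemma~\ref{lem:tab} for this map.

\subsection{The main separation}

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for every sufficiently large $n$, some function $f:\{0,1\}^n\to\{0,1\}$ has the following properties.
\begin{enumerate}
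\item Whenever $1\le B\le2^{c\sqrt{\log n}}$ and $1\le\log W\le2^{c\sqrt{\log n}}$, a one-pass algorithm computes $f$ on $B$-bounded streams of length at most $W$ with $O(B^5\log n\log W)$ bits.
\item Every randomized adaptive linear sketch for $f$ has total size at least $2^{c\sqrt{\log n}}$.
\item If an $S$-bit, $p$-pass algorithm computes $f$ on strict $n$-bounded streams of length at most $2n^2$, then $pS\ge2^{c\sqrt{\log n}}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take the largest $k$ with $n_0\le n$, so that $k=\Theta(\sqrt{\log n})$. The function ignores all but the first $n_0$ coordinates, so we may assume $n=n_0$. Define
\[
f(y)\coloneqq
\begin{cases}
\tab_{T_0}(\mu),&\text{if }y=E(\mu)\text{ for some }\mu,\\
0,&\text{otherwise.}
\end{cases}
\]
Items~2 and~3 follow from Proposition~\ref{prop:lower} with $Y=E$, since $N\ge2^k$.

For item~1, let $\calQ$ query $z_1,\dots,z_N$ in order. It keeps the current block and the parity of the table entries of the earlier blocks. It uses $\ell+1=O(\log n)$ bits of memory, and $\calQ^{P_\mu}=\tab_{T_0}(\mu)$. Run the algorithm of Corollary~\ref{cor:access} for $\calQ$.

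In parallel, choose five independent uniform vectors from the dual of the binary linear code $E(\{0,1\}^N)$, and maintain their inner products with $x$ modulo~$2$. If one of them is nonzero at the end, output $0$. Otherwise output the result of the simulation. A codeword always passes this test, and then the output is correct with probability at least $24/25$. Any other $y\in\{0,1\}^n$ fails the test with probability $31/32$.
\end{proof}

\begin{corollary}[Simple graphs versus multigraphs]\label{cor:graphs}
For every sufficiently large $v$, there is a Boolean function of simple graphs on $[v]$ with the following properties. It can be computed in one pass and $O(\log^2v)$ bits on streams of length $\poly(v)$ in which the graph is simple at all times. Every $S$-bit, $p$-pass algorithm that computes it on multigraph streams of length at most $v^4$ with a simple final graph has $pS\ge2^{\Omega(\sqrt{\log v})}$.
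\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $n=\binom v2$, and identify the coordinates with the pairs of vertices. Binary streams are those in which the graph stays simple, and strict streams are multigraph streams.
\end{proof}

\subsection{An explicit function}

To remove the fixed table, we encode it together with the message. The code gets longer. However, for a fixed table its coordinates are still the same $n_0$ functions of the message, up to complementation, so the same table remains hard.

\begin{theorem}\label{thm:explicit}
Theorem~\ref{thm:main} holds for a function $f$ that is computable in time $\poly(n)$, with $\log^{1/3}n$ in place of $\sqrt{\log n}$ throughout.
\end{theorem}

\begin{proof}
Let $k'\coloneqq70k^2$, $m_1\coloneqq3k-1$, $m_2\coloneqq3k'-1$, and $m\coloneqq m_1+m_2$. A table has $J2^\ell\le2^{k'}\le\binom{2k'}{k'}$ entries. By Lemma~\ref{lem:many} with $k'$ in place of $k$, there are points $z'_{j,\nu}\in\F^{m_2}$ and an $\F_2$-linear map $T\mapsto P'_T\in\calP_{m_2}$ such that
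\[
P'_T(z'_{j,\nu})=T(j,\nu)\quad\text{for all }(j,\nu)\in[J]\times\{0,1\}^\ell,\qquad P'_T(0)=0.
\]
For $(z,z')\in\F^{m_1}\times\F^{m_2}$, put
\[
P_{\mu,T}(z,z')\coloneqq P_\mu(z)+P'_T(z').
\]
The first $m_1$ coordinates of $v(\lambda)\in\F^m$ form the vector $v(\lambda)$ of $\F^{m_1}$. The last $m_2$ form $\lambda^{m_1}$ times the vector $v(\lambda)$ of $\F^{m_2}$. Hence $P_{\mu,T}$ is ruled. Moreover,
\begin{equation}\label{eq:read}
P_{\mu,T}(z_i,0)=\mu_i,\qquad P_{\mu,T}(0,z'_{j,\nu})=T(j,\nu).
\end{equation}

As before, we may take $n=q^m(q-1)$, so that $\log n=\Theta(k^3)$. Define $f(y)\coloneqq\tab_T(\mu)$ if $y=\Enc(P_{\mu,T})$ for some pair $(\mu,T)$, and $f(y)\coloneqq0$ otherwise. By \eqref{eq:read}, the only possible pair can be read off from $y$. Re-encoding it takes $2^{O(k^2)}$ small determinants per coordinate. So $f$ is well defined and computable in polynomial time.

For the upper bound, let $\calQ$ treat the blocks in order. It reads $\mu^j$ with $\ell$ queries and then reads $T(j,\mu^j)$ with one more. This takes $N+J\le2\cdot4^k$ queries and $\ell+1$ bits of memory, and $m\le300k^2$. So Corollary~\ref{cor:access} applies. The vectors $\Enc(P_{\mu,T})$ form a binary linear code, and we test membership as in the proof of Theorem~\ref{thm:main}.

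For the lower bounds, put $Y(\mu)\coloneqq\Enc(P_{\mu,T_0})$. Its coordinate $((z,z'),a)$ equals
\[
E(\mu)(z,a)\oplus\Tr(aP'_{T_0}(z')),
\]
and the second term does not depend on $\mu$. Thus Proposition~\ref{prop:lower} applies and gives the bound $N/16-2=2^{\Omega(\log^{1/3}n)}$.
\end{proof}

\section*{AI Methodology}

The question, the proofs, and the text of this paper were produced by an AI system (Claude). The proofs have not been refereed or formally verified.

\appendix

\section{Proof for Section~\ref{sec:prelim}}\label{app:curve}

\begin{proof}[Proof of Fact~\ref{fact:curve}]
By interpolation, the points $\gamma(\tau)$ for $\tau\in\F$ are uniform and $r$-wise independent. Put $X_\tau\coloneqq\varphi(\gamma(\tau))-\E\varphi$, so that $\E X_\tau=0$ and $|X_\tau|\le2$. In the expansion of $\E(\sum_\tau X_\tau)^r$, a tuple of indices contributes zero if some index occurs exactly once. Every other tuple has at most $r/2$ distinct entries, and there are at most $q^{r/2}(r/2)^r$ such tuples. Therefore
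\[
\E\Bigl(\frac1q\sum_\tau X_\tau\Bigr)^r\le q^{-r}\cdot2^r\cdot q^{r/2}(r/2)^r=\Bigl(\frac r{\sqrt q}\Bigr)^r.
\]
Since $r$ is even, Markov's inequality gives the claim.
\end{proof}

\end{document}
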